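\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SSS}{\mathbb{S}^{n-1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gi}{\mathcal{G}_{\mathrm{inv}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Gibbs states of long-range vector ferromagnets]{Gibbs states of planar\\ long-range vector ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spin $O(n)$ model on $\Z^2$, $n\ge2$, with couplings
$|x-y|^{-2-s}$, $s\in(0,1)$. At every temperature at which the spontaneous
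magnetization is positive, we prove that all Gibbs measures are translation
invariant. As a consequence, the extremal Gibbs measures are the rotations of
a single state. In particular, the long-range XY model has no vortex states
in this regime.
\end{abstract}

\maketitle

\section{Introduction}

This article describes all the Gibbs measures of a two-dimensional
ferromagnet in which a continuous symmetry is spontaneously broken.

\medskip

For the nearest-neighbor Ising model on $\Z^2$, the theorem of Aizenman and
Higuchi \cite{Aiz,Hig} says that every Gibbs measure is a mixture of the two
pure phases: no boundary condition can hold an interface near the origin. The
analogous result for the Potts model below the critical temperature is in
\cite{CDIV}, which also discusses the general conjecture that extremal Gibbs
measures in two dimensions are periodic. These proofs rely on planarity. For
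Ising couplings $|x-y|^{-\alpha}$, the states produced by Dobrushin boundary
conditions were shown to be translation invariant in \cite{CELR}.

For vector spins with couplings $|x-y|^{-\alpha}$, the rotation symmetry is
unbroken when $\alpha\ge4$ \cite{Pfi}, and is broken at low temperature when
$2<\alpha<4$ \cite{KP,FILS}. In the latter case it is natural to ask whether
the direction of the magnetization is all that distinguishes two extremal
states. For the XY model, correlation inequalities answer this question {\it
within the class of translation invariant measures}, outside a countable set
of temperatures \cite{MMP,FP}. The difficulty lies in the other measures.
The role of interfaces is now played by {\bf vortices}, whose relation with
the breaking of translation invariance was examined for short-range models by
Fr\"ohlich and Pfister \cite{FP}. To the best of our knowledge, translation
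invariance of all Gibbs measures of the long-range model was not known at any
temperature in the ordered phase.

Our first result (Theorem~\ref{TI}) establishes this property for
$2<\alpha<3$, for every number $n\ge2$ of spin components, and in the whole
ordered phase. Our second result (Theorem~\ref{CLASS}) deduces the complete
classification of the Gibbs measures. Both rest on a description of typical
configurations at large scales in terms of fractional harmonic maps
(Proposition~\ref{BLOW}).

The restriction $\alpha<3$ makes the interaction of a box with its exterior
comparable to the energy of a macroscopic variation of the spins, and is used
in an essential way. We do not treat the range $3\le\alpha<4$, nor the
temperatures at which the spontaneous magnetization vanishes.

\medskip

We now give the precise statements. Fix $n\ge2$, $s\in(0,1)$ and $\beta>0$,
and set
$$ J_{xy}:=\beta\,|x-y|^{-2-s}\quad(x\ne y\in\Z^2),\qquad J_{xx}:=0.$$
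A probability measure on configurations $S:\Z^2\to\SSS$ is a {\bf Gibbs
measure} if, for every finite $\Lambda$, the conditional law of the spins in
$\Lambda$ given the others has density proportional to
$$ \exp\Big(\sum_{\{x,y\}\cap\Lambda\ne\varnothing}J_{xy}\,S_x\cdot S_y\Big)$$
with respect to the uniform measure. We denote by $\G$ the set of Gibbs
measures and by $\Gi$ the subset of translation invariant ones. The {\bf
spontaneous magnetization} is
$$ m:=\max\{|\mu(S_0)|\,:\,\mu\in\Gi\}.$$
It is positive for large $\beta$ \cite{FILS}. {\it Throughout the paper we
assume that $m>0$.}

A map $u\in H^{s/2}_{\rm loc}(\R^2,\SSS)$ is an {\bf entire minimizer} if, for
every ball $B$, it minimizes
$$ \iint_{\R^4\setminus(B^c\times B^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{2+s}}\,dx\,dy$$
among the $\SSS$-valued maps which differ from $u$ in a compact subset of $B$.
By a theorem of Millot, Pegon and Schikorra \cite[Theorem 1.3]{MPS},
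\begin{equation}\label{REG}
\text{an entire minimizer is continuous outside a locally finite set.}
\end{equation}
Let $\mathcal X$ be the unit ball of $L^\infty(\R^2,\R^n)$, which is compact
in the weak-$*$ topology. For $a\in\Z^2$ and $r\ge1$, the {\bf blow-down} of a
configuration is the element $u_{a,r}(y):=S_{a+\lfloor ry\rfloor}$ of
$\mathcal X$.

\begin{proposition}\label{BLOW}
There is a compact set $\M\subset\mathcal X$, each element of which is $m$
times an entire minimizer, with the following property. For every open set
$\mathcal U\supset\M$ there are $c,r_0>0$ such that
$$ \mu(u_{a,r}\notin\mathcal U)\le e^{-cr^{2-s}}
\qquad\text{for all $\mu\in\G$, $a\in\Z^2$ and $r\ge r_0$.}$$
\end{proposition}

Proposition~\ref{BLOW} does not exclude a vortex at the origin, since
minimizers may have point singularities. Our main result shows that such a
singularity leaves no trace in infinite volume.

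\begin{theorem}\label{TI}
Every Gibbs measure is translation invariant.
\end{theorem}

\begin{theorem}\label{CLASS}
For every $e\in\SSS$ there is exactly one $\mu^e\in\G$ with $\mu^e(S_0)=me$.
The measures $\mu^e$ are the extremal Gibbs measures, and every $\mu\in\G$ has
the form $\int\mu^e\,d\rho(e)$ for a probability measure $\rho$ on $\SSS$.
\end{theorem}

The proof compares a state with its translate. In the continuum, translating
a configuration by one unit inside a ball of radius $R$ has a second order cost
$O(R^{-s})$; this is the estimate used by Savin and Valdinoci \cite{SV} to
classify nonlocal minimal cones in the plane. Related energy and entropy
comparisons in statistical mechanics go back to \cite{BLP,Pfi}. On the lattice
at positive temperature, a translation cannot be cut off smoothly, and a sharp
cut costs at least order $R$. We therefore translate a noisy average $\phi$ of
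the spins, taken at a scale $\ell$ slightly smaller than $R$. The law of $\phi$
barely notices the translation. Given $\phi$, the spins interact only at range
$2\ell$, and $\phi$ acts on them as an external field. By \eqref{REG}, this
field has a well-defined local direction along some circle, and we prove that
it then screens the interior of the circle from the exterior.

The field $\phi$ is a Hubbard--Stratonovich field; we refer to \cite{BBD} for
its multiscale version and its interpretation as a noisy observation. The
screening uses the clusters of Wolff, Edwards and Sokal \cite{Wol,ES}, and the
method of Penrose and Lebowitz \cite{PL} (see also \cite{FR}) for deducing
decay of correlations from the Lee--Yang theorem. That theorem is classical for
$n=2,3$ \cite{Dun,LS}, and was recently proved for all $n$ in \cite{LY}.

The paper is organized as follows. Section~\ref{S2} introduces $\phi$ and the
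Lee--Yang estimates, and Section~\ref{S3} contains the proof of
Proposition~\ref{BLOW}. Sections~\ref{S4} and~\ref{S5} deal with screening,
and Section~\ref{S6} relates $\phi$ to the blow-down. Theorems~\ref{TI}
and~\ref{CLASS} are proved in Sections~\ref{S7} and~\ref{S8}.

\section{Scale decomposition and Lee--Yang estimates}\label{S2}

In this section we collect the basic tools. The constants $c,C>0$ may change
from line to line and may depend on $n,s,\beta$. We write $B_r(x)$ for
Euclidean balls and $Q_r(x):=\{y\in\Z^2:|y-x|_\infty\le r\}$, omitting the
center when it is the origin or is clear from the context.

Fix a radial function $g\in C^\infty_0(B_1)$ with $g\ge0$ and $\int g=1$. Let
$g_t(x):=t^{-2}g(x/t)$ and
$$ A(z,t):=\sum_{x\in\Z^2}g_t(x-z)\,S_x .$$
For $0\le t_1<t_2\le\infty$ we set
$$ K^{t_1,t_2}_{xy}:=\gamma\int_{t_1}^{t_2}\!\!\int_{\R^2}
g_t(x-z)\,g_t(y-z)\,dz\,\frac{dt}{t^{1+s}} .$$
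By homogeneity, we can choose $\gamma$ so that $K^{0,\infty}_{xy}=J_{xy}$ for
$x\ne y$. Diagonal couplings play no role, since $|S_x|=1$, and we set them
to zero when $t_1=0$. The entries of $K^{t_1,t_2}$ are nonnegative and vanish
for $|x-y|\ge2t_2$. For $t_1\ge1$ this matrix is positive semidefinite, with
row sums at most $Ct_1^{-s}$ and diagonal entries at most $Ct_1^{-2-s}$. We put
$K^\ell:=K^{\ell,\infty}$, $\kappa_\ell:=\gamma\ell^{-s}/s$ and
\begin{equation}\label{PSI}
\Psi^\ell(x):=\frac{(K^\ell S)_x}{\kappa_\ell}
=s\ell^s\int_\ell^\infty\!\!\int_{\R^2}g_t(x-z)\,A(z,t)\,dz\,\frac{dt}{t^{1+s}}.
\end{equation}
Thus $\Psi^\ell(x)$ is an average of values of $A$.

A {\bf model} on a finite set $\Lambda$, with couplings $0\le K_{xy}\le J_{xy}$
and fields $b_x\in\R^n$, is the probability measure with density
$$ \frac1{Z(b)}\exp\Big(\sum_{\{x,y\}\subset\Lambda}K_{xy}S_x\cdot S_y
+\sum_{x\in\Lambda}b_x\cdot S_x\Big).$$
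We denote its expectations by $\langle\cdot\rangle$ and its covariances by
$\langle\cdot\,;\cdot\rangle$.

Let $S$ have law $\mu\in\G$. Let $\xi:\Z^2\to\R^n$ be a centered Gaussian
field, independent of $S$, whose $n$ components are independent with covariance
$K^\ell$. The {\bf observed field at scale $\ell$} is
$$ \phi:=K^\ell S+\xi=\kappa_\ell\Psi^\ell+\xi .$$
The bound on the diagonal of $K^\ell$ gives
\begin{equation}\label{NOISE}
\PP(|\xi_x|\ge\delta\kappa_\ell)\le C\exp(-c\,\delta^2\ell^{2-s}).
\end{equation}

\begin{lemma}\label{OBS}
Let $\Lambda$ be finite. Given $\phi|_\Lambda$ and the spins outside $\Lambda$,
the spins in $\Lambda$ follow the model with couplings $K^{0,\ell}$ and fields
$\phi_x+\sum_{y\notin\Lambda}K^{0,\ell}_{xy}S_y$.
\end{lemma}

\begin{proof}
By the Cameron--Martin formula, the likelihood of $\phi|_\Lambda$, as a function
of $S|_\Lambda$, is proportional to
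$$ \exp\Big(\sum_{x\in\Lambda}\phi_x\cdot S_x
-\sum_{\{x,y\}\cap\Lambda\neq\varnothing}K^\ell_{xy}S_x\cdot S_y\Big).$$
The claim follows from Bayes' formula.
\end{proof}

Given a unit vector $e$, we denote by $v^\perp$ the component of $v$ orthogonal
to $e$. The Lee--Yang theorem, in the form of \cite[Theorem 1.1]{LY}, states
that for nonnegative couplings and complex fields
\begin{equation}\label{LYT}
Z(b)\ne0\quad\text{whenever}\quad
\Re b_x\cdot e>|\Im b_x^\perp|\ \text{ for all }x\in\Lambda.
\end{equation}
Notice that the real parts of the transverse fields are arbitrary.

\begin{lemma}\label{MOM}
Suppose that the fields of a model satisfy $b_x\cdot e\ge h>0$ for all $x$. Let
$F$ be a monomial of degree $k$ in the spin components. Then
\begin{equation}\label{ROW}
\sum_y|\langle F;S_y\rangle|\le C_k/h .
\end{equation}
Moreover, if $\zeta e$ is added to all the fields, then $\langle F\rangle$ is
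holomorphic in $\{\Re\zeta>-h\}$, and
\begin{equation}\label{GROW}
|\langle F\rangle|\le C_k(1+|\zeta|/h)^{2k}\qquad\text{for }\Re\zeta\ge-h/2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be an entire function of exponential type at most $2$, without zeros in
$\{\Re\zeta\ge0\}$. Levin's theorem \cite[Theorem 7.8.1]{Boa}, applied to
$e^{2\zeta}f(\zeta)$, gives $e^{2x}|f(x)|\ge e^{-2x}|f(-x)|$ for $x>0$. Hence
$\Re(f'(0)/f(0))\ge-2$.

Let $\mathcal T$ be the domain in \eqref{LYT}. Complete $e$ to an orthonormal
basis $e,e_2,\dots,e_n$, and let $v$ be either $e$ or one of the vectors
$e+ie_j/2$. Adding $\zeta v$ to $b_x$, with $\Re\zeta\ge0$, maps $\mathcal T$
into itself, and $|v\cdot S_x|\le2$. Let $G$ be the Laplace transform of a
complex measure on $(\SSS)^\Lambda$, with no zeros in $\mathcal T$. By the
previous paragraph, the operator $D:=3+v\cdot\nabla_{b_x}$ satisfies
$\Re(DG/G)\ge1$ in $\mathcal T$. In particular $DG$ has the same properties as
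$G$. Iterating, we find that for any operators $D_1,\dots,D_k$ of this kind the
quotients
$$ q_j:=\frac{D_j\cdots D_1Z}{D_{j-1}\cdots D_1Z}$$
have real part at least $1$ in $\mathcal T$. Furthermore
$q_1\cdots q_j=\langle\prod_{i\le j}(3+v_i\cdot S_{x_i})\rangle$, so that
$|q_j|\le5^j$ at real fields.

The Schwarz--Pick lemma in the half-plane $\{\Re\zeta>-h\}$ now gives
$|q_j(b+\zeta e)|\le C_k(1+|\zeta|/h)^2$ for $\Re\zeta\ge-h/2$. In a disc it
gives $|q_j(b+w)|\le C_k$ for complex $w$ with $\max|w_x|\le h/4$. Since $F$ is
a linear combination of a bounded number of the above products, \eqref{GROW}
follows, and \eqref{ROW} is a consequence of Cauchy's estimate.
\end{proof}

We shall combine \eqref{GROW} with the following case of the two-constants
theorem. Let $0<h\le H$ and $\e\le1$. If $G$ is holomorphic in $\{\Re\zeta>-h\}$,
if $|G|\le M$ in $\{\Re\zeta\ge-h/2,\ |\zeta|\le4H\}$, and if $|G|\le M\e$ on
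the segment $[H,2H]$, then
\begin{equation}\label{TWO}
|G(0)|\le M\e^{\,ch/H}.
\end{equation}
Indeed, in this domain the harmonic measure of the segment, seen from the
origin, is at least $ch/H$.

\section{Blow-down limits and proof of Proposition~\ref{BLOW}}\label{S3}

We first check that the length of the magnetization is the same in all ergodic
phases. For the variational principle and its standard consequences we refer
to \cite[Chapters 15 and 16]{Geo}.

\begin{lemma}\label{SAME}
Every ergodic $\nu\in\Gi$ satisfies $|\nu(S_0)|=m$.
\end{lemma}

\begin{proof}
For a translation invariant probability measure $\rho$, let $\mathcal F_\ell(\rho)$
be its specific entropy plus $\frac12\sum_yK^{0,\ell}_{0y}\rho(S_0\cdot S_y)$.
The elements of $\Gi$ are the maximizers of
$\mathcal F_\ell(\rho)+\frac12\sum_yK^\ell_{0y}\rho(S_0\cdot S_y)$. Also,
$$ p_\ell(h):=\max_\rho\big(\mathcal F_\ell(\rho)+h\,\rho(S_0\cdot e)\big)$$
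is the pressure of the couplings $K^{0,\ell}$ in the field $he$, and does not
depend on $e$. Let $\bar\kappa:=\sum_yK^\ell_{0y}$ and $a:=|\nu(S_0)|$. By
positive semidefiniteness, for all $\rho$ and $x\ge0$,
$$ \sum_yK^\ell_{0y}\,\rho(S_0\cdot S_y)\ge\bar\kappa\,|\rho(S_0)|^2
\ge\bar\kappa\,\big(2x\rho(S_0\cdot e)-x^2\big).$$
For $\rho=\nu$ the left-hand side is $\bar\kappa(a^2+o(1))$ as $\ell\to\infty$,
by the mean ergodic theorem. Consequently
$$ p_\ell(\bar\kappa x)-\tfrac12\bar\kappa x^2
\le\mathcal F_\ell(\nu)+\tfrac12\bar\kappa a^2+o(\bar\kappa)
\le p_\ell(\bar\kappa a)-\tfrac12\bar\kappa a^2+o(\bar\kappa).$$
Along a subsequence, which does not depend on $\nu$, the $1$-Lipschitz functions
$x\mapsto(p_\ell(\bar\kappa x)-p_\ell(0))/\bar\kappa$ converge to some $f$. We
have shown that $a$ maximizes $f(x)-x^2/2$ on $[0,\infty)$.

A partition function in the uniform field $he$ is even and of exponential type
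in $h$, and its zeros are imaginary by \eqref{LYT}. It thus has the form
$Z(0)\prod_j(1+h^2/t_j^2)$. Hence $y\mapsto f(\sqrt y)$ is a pointwise limit of
Bernstein functions. So it is a Bernstein function, and in particular it is
concave and real analytic on $(0,\infty)$. If $f(\sqrt y)-y/2$ had two
maximizers, it would be constant on an interval, and then everywhere, which is
impossible as $f(x)\le x$. Therefore $a$ does not depend on $\nu$, and it equals
$m$ by the ergodic decomposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{BLOW}]
Let $C_0$ be a large constant. We define $\M$ as the set of $u\in\mathcal X$
such that, for every square $Q$ of side $\rho$, every $t\in(0,\rho]$ and every
unit vector $e$,
\begin{align}
&|Q|^{-1}\textstyle\int_Qu\cdot e\le m,\label{Ca}\\
&\big(|Q|^{-1}\textstyle\int_Q|g_t*u|^2\big)^{1/2}\ge m-C_0(t/\rho)^{s/2},\label{Cb}\\
&[g_t*u]^2_{H^{s/2}(Q)}\le C_0\,\rho^{2-s},\label{Cc}
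\end{align}
and such that
\begin{equation}\label{Cd}
\iint_{\R^4}\frac{u(x)\cdot u(y)-\mathsf R(x)u(x)\cdot\mathsf R(y)u(y)}{|x-y|^{2+s}}\,dx\,dy\ge0
\end{equation}
for every $\mathsf R:\R^2\to SO(n)$ which is constant on each of finitely many
disjoint squares and is the identity elsewhere. Since $s<1$, the kernel acting
on $u(x)\otimes u(y)$ in \eqref{Cd} is integrable. Hence each condition has the
form $\Phi(u)\le0$ with $\Phi$ continuous on $\mathcal X$, and $\M$ is compact.
The compact set $\mathcal X\setminus\mathcal U$ is covered by finitely many sets
$\{\Phi>\delta\}$. For the probability estimate it thus suffices to prove that,
for each $\Phi$ and $\delta>0$,
\begin{equation}\label{EACH}
\mu(\Phi(u_{a,r})>\delta)\le e^{-cr^{2-s}}\qquad\text{for large $r$, uniformly in $\mu$ and $a$.}
\end{equation}

{\it Condition \eqref{Ca}.} Let $F$ be a continuous local function. The average
of its translates over a square of side $L$ exceeds $\max_{\nu\in\Gi}\nu(F)+\delta$
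with probability at most $e^{-cL^2}$, for large $L$, uniformly in $\mu\in\G$.
This standard bound follows from the exponential Chebyshev inequality, because
the pressure exists uniformly in the boundary conditions and its right derivative
in the direction $F$ is $\max_{\Gi}\nu(F)$. We apply it to $F=S_0\cdot e$.

{\it Conditions \eqref{Cb} and \eqref{Cc}.} Let $L$ be an even integer with
$0\le L-10\rho r<2$, and let $\EE_L$ refer to the torus of side $L$ with
periodized couplings. A square of side $4\rho r$ interacts with its complement
with total strength at most $CL^{2-s}$. So the marginal of $\mu$ on such a
square is at most $e^{CL^{2-s}}$ times that of the torus measure.

The couplings $J$ are reflection positive, and Gaussian domination \cite{FILS}
gives
$$ \EE_L\exp\Big(\sum_xv_x\cdot S_x\Big)\le\exp\Big(C\sum_{k\ne0}|k|^{-s}|\hat v(k)|^2\Big)
\qquad\text{if }\sum_xv_x=0,$$
where the Fourier transform is unitary and $k\in[-\pi,\pi)^2$. Consider a
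quadratic form $q(S)=\sum_{k\ne0}\hat q(k)|\hat S(k)|^2$ with
$0\le\hat q(k)|k|^{-s}\le M$ and $\sum\hat q(k)|k|^{-s}\le T$. Writing
$e^{cq/M}$ as a Gaussian average of exponentials of linear forms, we obtain
$\EE_Le^{cq/M}\le e^{CT/M}$. Consequently, any function of the spins in the
above square which is bounded by $q$ is at most
\begin{equation}\label{QUAD}
C\,(T+ML^{2-s}),
\end{equation}
outside an event of $\mu$-probability $e^{-L^{2-s}}$.

Let $A_t$ be the convolution of $S$ with the restriction of $g_t$ to the
lattice, normalized to have sum one. It differs from $A(\cdot,t)$ by $O(1/t)$.
Its multiplier is $1+O(t|k|)$ and is bounded by $C(1+t|k|)^{-2}$. For
$q=\sum J_{xy}|A_{tr}(x)-A_{tr}(y)|^2$ we can take $M=C$ and $T=C(\rho/t)^2$, and
\eqref{QUAD} gives \eqref{EACH} for \eqref{Cc}.

For $q=\sum_x|A_{tr}(x)-A_{t_0}(x)|^2$, with $t_0$ fixed, we can take $M=C(tr)^s$
and $T=CL^2t_0^{s-2}$. Thus the mean of $|A_{tr}-A_{t_0}|^2$ on $a+rQ$ is at most
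$C(t_0^{s-2}+(t/\rho)^s)$. By Lemma~\ref{SAME} and Jensen's inequality,
$\nu(|A_{t_0}(0)|^2)\ge m^2$ for all $\nu\in\Gi$. The bound used for \eqref{Ca},
with $F=-|A_{t_0}(0)|^2$, then shows that the mean of $|A_{t_0}|^2$ is at least
$m^2-1/t_0$, outside an event of probability $e^{-cL^2}$. Choosing $t_0$ large, we get
\eqref{EACH} for \eqref{Cb}.

{\it Condition \eqref{Cd}.} The map $S_x\mapsto\mathsf R((x-a)/r)S_x$ changes
finitely many spins and preserves the uniform measure. Hence the resulting
change of energy $\Delta$ satisfies $\mu(e^{-\Delta})=1$. Moreover $\Delta$ is
$\frac\beta2r^{2-s}$ times the integral in \eqref{Cd} for $u_{a,r}$, up to a
uniform error $o(r^{2-s})$. So \eqref{EACH} follows from Markov's inequality.

{\it Minimality.} Let $u\in\M$. Sending $t\to0$ in \eqref{Cb} and \eqref{Cc},
and using \eqref{Ca}, we see that $|u|=m$ a.e.\ and $u\in H^{s/2}_{\rm loc}$. Let
$v$ be a competitor of finite energy with $|v|=m$. Cover the support of $v-u$ by
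squares $Q$ of a grid of mesh $\delta$. In each of them choose a value $u_Q$ of
$u$ such that $\delta^{-s}\|u-u_Q\|^2_{L^2(Q)}\le C[u]^2_{H^{s/2}(Q)}$, and choose
$v_Q$ likewise. Let $\mathsf R$ be equal on $Q$ to a rotation $\mathsf R_Q$ with
$\mathsf R_Qu_Q=v_Q$. Then
$$ \mathsf Ru-v=\sum_Q\chi_Q\,\big(\mathsf R_Q(u-u_Q)-(v-v_Q)\big).$$
Since $s/2<1/2$, the fractional Hardy inequality
$$\int_Q\frac{|f|^2}{\operatorname{dist}(x,\partial Q)^s}\,dx
\le C\big([f]^2_{H^{s/2}(Q)}+\delta^{-s}\|f\|^2_{L^2(Q)}\big)$$
holds, and it yields
$$ [\mathsf Ru-v]^2_{H^{s/2}(\R^2)}\le C\sum_Q\big([u]^2_{H^{s/2}(Q)}+[v]^2_{H^{s/2}(Q)}\big).$$
The right-hand side tends to zero with $\delta$. By \eqref{Cd}, the energy of $u$
does not exceed that of $\mathsf Ru$, and hence it does not exceed that of $v$.
\end{proof}

By \eqref{Cb}, every $u\in\M$ satisfies $g_t*|g_{\e t}*u|\ge m-C\e^{s/2}$.
Proposition~\ref{BLOW} thus has the following consequence. For every $\eta>0$
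there is $\e\in(0,\eta)$ such that, for large $r$ and with probability at least
$1-e^{-c_\eta r^{2-s}}$,
\begin{equation}\label{ORDER}
|A(z,t)|\le m+\eta\qquad\text{and}\qquad\int g_t(z-z')\,|A(z',\e t)|\,dz'\ge m-\eta
\end{equation}
for all $z\in B_r(a)$ and $t\in[r/2,r]$.

\section{Clusters pointing against the field}\label{S4}

An arbitrary boundary condition produces fields to which \eqref{LYT} does not
apply. The goal of this section is to remove this obstruction.

We consider a model on $\Lambda$ with couplings $K\le K^{0,\ell}$. Fix a unit
vector $e$ and write $\sigma_x:=S_x\cdot e$. Given the spins, we open each bond
$\{x,y\}$ independently with probability $1-\exp(-2K_{xy}(\sigma_x\sigma_y)_+)$.
Given all the $|\sigma_x|$ and $S_x^\perp$, the signs of the $\sigma_x$ form an
Ising model with couplings $K_{xy}|\sigma_x||\sigma_y|$ and fields
$(b_x\cdot e)|\sigma_x|$, and the bonds are its Edwards--Sokal bonds. The sign
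of $\sigma$ is constant on each cluster. We call a cluster, possibly a single
site, {\bf negative} if $\sigma<0$ on it.

\begin{lemma}\label{NEG}
Suppose that $b_x\cdot e\ge h>0$ in $\Lambda\cap Q_{2w}$, with $w\ge1$, and let
$L:=\ell+\ell^{1-s}/h$. Let $\mathcal C$ be the union of the negative clusters
which are not contained in $Q_{2w}$. Then
\begin{equation}\label{NEG1}
\PP(\mathcal C\cap Q_w\ne\varnothing)\le Cw^2e^{-cw/L}.
\end{equation}
Moreover, if $f\ge0$ is supported in $Q_w$ and $\delta>0$, then
\begin{equation}\label{NEG2}
\PP\Big(\sum_xf_x\sigma_x\le-2\delta\Big)
\le\frac{C\|f\|_\infty w^2}{\delta}\,e^{-cw/L}+e^{-\delta h/\|f\|_\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal V(\rho):=\EE\sum_{x\in\mathcal C\cap Q_\rho}|\sigma_x|$. For
$\rho\le2w$, let $\mathcal O\subset\mathcal C$ be the set of negative sites
outside $Q_\rho$ which are joined to $\Lambda\setminus Q_{2w}$ by an open path,
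possibly trivial, avoiding $Q_\rho$. We condition on the moduli $|\sigma_x|$, on
the $S_x^\perp$, on the signs outside $Q_{2w}$, and on $\mathcal O$. The weight
of a closed bond does not depend on the signs. So the signs in
$Q_{2w}\setminus\mathcal O$ form an Ising model with fields at least
$h|\sigma_y|$, plus the fields $-c_y|\sigma_y|$ produced by the bonds from
$\mathcal O$ to $Q_\rho$. Here
$$ c_y:=\sum_{x\in\mathcal O}K_{xy}|\sigma_x|\qquad(y\in Q_\rho).$$
Let $Z_-$ be its partition function, and let $Z_+$ be obtained by replacing
$-c_y$ with $c_y$. Flipping the signs on $\mathcal C$ maps the spin and bond
configurations of the first model injectively to those of the second. It
multiplies their weight by at least
$\exp(2h\sum_{\mathcal C\setminus\mathcal O}|\sigma_x|)$. The conditional
expectation of this factor is therefore at most $Z_+/Z_-\le\exp(2\sum c_y)$. By
Jensen's inequality,
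$$ h\,\mathcal V(\rho)\le\EE\sum_{x\in\mathcal C\setminus Q_\rho}|\sigma_x|
\sum_{y\in Q_\rho}K_{xy}.$$
We sum this over the integers $\rho\in[\rho_0,\rho_0+N)$. A pair $(x,y)$ is
counted at most $|x-y|$ times, and $\sum_yK_{xy}|x-y|\le C\ell^{1-s}$. Hence
$$ Nh\,\mathcal V(\rho_0)\le C\ell^{1-s}\,\mathcal V(\rho_0+N+2\ell).$$
Taking $N$ to be a large multiple of $L$ and iterating, we obtain
$\mathcal V(w+2\ell)\le Cw^2e^{-cw/L}$ when $w\ge CL$. For smaller $w$ the lemma
is trivial.

If $\mathcal C$ meets $Q_w$, then some bond from $\mathcal O$ (defined with
$\rho=w$) to $Q_w$ is open. Since $\mathcal O$ does not depend on the states of
these bonds, the expected number of open ones is at most
$2\,\EE\sum c_y\le C\mathcal V(w+2\ell)$. This proves \eqref{NEG1}.

As for \eqref{NEG2}, the contribution of $\mathcal C$ to the sum is handled by
Markov's inequality. Given $\mathcal C$, the moduli, the transverse components
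and the exterior signs, the remaining signs form an Ising model with fields at
least $h|\sigma_y|$. An Ising partition function is increasing in nonnegative
fields. Hence
$\EE\exp(-h\|f\|_\infty^{-1}\sum_{x\notin\mathcal C}f_x\sigma_x)\le1$, and
\eqref{NEG2} follows.
\end{proof}

Next we show that conditioning on a set of spins, together with the negative
clusters attached to it, can only increase the component of the field along
$e$. For $X\subset\Lambda$, let $\hat X$ be the union of $X$ and of the negative
clusters which meet $X$.

\begin{lemma}\label{DATA}
There are random vectors $v_y\in e^\perp$, $y\in\Lambda\setminus\hat X$, such
that the triple $\D:=(\hat X,S|_{\hat X},v)$, which we call the {\bf data of
$X$}, has the following properties.
\begin{enumerate}
\item[(i)] Given $\D$, the spins in $\Lambda\setminus\hat X$ follow a model with
the same couplings and with fields $b'$. We have $b'_y\cdot e\ge b_y\cdot e$ and
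$|b_y'-b_y|\le C+|v_y|$, and $b'_y=b_y$ if $\operatorname{dist}(y,\hat X)\ge2\ell$.
\item[(ii)] $\PP(|v_y|>M)\le CM^{-1/2}$ for $M\ge1$.
\item[(iii)] Let $Y\supset X$, and let $Y'$ be the $2\ell$-neighborhood of $Y$.
On the event $\{\hat X\subset Y\}$, the conditional law of $\D$ given $S$ depends
only on the spins and the couplings in $Y'$. On the same event, the law of $\D$
is $Z(\D)/Z$ times a measure which depends only on the couplings and fields in
$Y'$, where $Z(\D)$ is the partition function of the model in {\rm(i)}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the set of negative sites of $\hat X$. Fixing $\hat X$ imposes a
condition inside $\hat X$, and requires that all bonds from $N$ to
$\Lambda\setminus\hat X$ be closed. Such a closed bond has weight
$\exp(K_{xy}S_x^\perp\cdot S_y^\perp-K_{xy}|\sigma_x||\sigma_y|)$. Thus the spin
at $y\notin\hat X$ receives the additional field
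$$ \sum_{x\in N}K_{xy}S_x^\perp+\sum_{x\in\hat X\setminus N}K_{xy}S_x,$$
whose component along $e$ is nonnegative. It also receives the factor
$\exp(-c_y|\sigma_y|)$, where $c_y:=\sum_{x\in N}K_{xy}|\sigma_x|\le C$.

This factor is a mixture of transverse fields. Indeed, let $T$ be the time at
which a Brownian motion first hits $c_y$, and let $\mathsf N$ be an independent
standard Gaussian vector in $e^\perp$. Since $\sigma_y^2=1-|S_y^\perp|^2$,
$$ e^{-c_y|\sigma_y|}=\EE\,e^{-T\sigma_y^2/2}
=\EE\,\big[e^{-T/2}\,e^{\sqrt T\,\mathsf N\cdot S_y}\big]
=:\int_{e^\perp}e^{v\cdot S_y}\,\pi_{c_y}(dv).$$
Given the spins and $\hat X$, we sample the $v_y$ independently, with laws
$e^{c_y|\sigma_y|+v\cdot S_y}\pi_{c_y}(dv)$. Then (i) and (iii) hold by
construction. Under this law $v_y=TS_y^\perp+\sqrt T\,\mathsf N'$, where
$\mathsf N'$ is standard Gaussian and the law of $T$ is tilted by a density
bounded by $e^{c_y}$. Since the hitting time satisfies $\PP(T>M)\le CM^{-1/2}$,
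(ii) follows.
\end{proof}

\section{Screening of the boundary conditions}\label{S5}

In this section we prove that a field of size $\ell^{-s}$ screens an interaction
of range $2\ell$ within a distance much smaller than $\ell^{1+s/2}$. A direct
use of \eqref{TWO} would only give the distance $\ell^{1+s}$, which is too large
for our purposes.

For the rest of the paper we fix exponents
\begin{equation}\label{EXP}
\frac12<\omega<\frac1{1+s},\qquad s(1-\omega)<\lambda<\frac s2 .
\end{equation}
We let $R\to\infty$ along the powers of $2$, and take $\ell$ to be a power of $2$
such that $R$ is comparable to $\ell^{1+\lambda}$. A quantity is {\bf negligible}
if it is $O(\ell^{-p})$ for every $p$, uniformly in the models considered. In
this section we also fix $c_0,\delta>0$, on which constants may depend.

A model is {\bf admissible} if it lives in a square of side at most $\ell^2$,
its couplings are $a_xa_yK^{0,\ell}_{xy}$ with $a_x\in[0,1]$, and its fields
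satisfy $b_x\cdot e\ge c_0\ell^{-s}$. We call $(a_x,b_x)$ its {\bf parameters}.
Deleting a site amounts to taking $a_x=0$. We can thus always assume that two
admissible models under comparison have the same set of sites $\Lambda$.

\begin{proposition}\label{LOC}
Suppose that two admissible models, with the same $e$, have the same parameters
in $Q_W(x_0)$, where $W\ge\delta R$. If $F$ is a monomial of fixed degree in the
spins of $Q_{2\ell}(x_0)$, then $\langle F\rangle_1-\langle F\rangle_2$ is
negligible.
\end{proposition}

\begin{proof}
Let $t:=\ell^\omega$ and $H:=C_1t^{-s}$, where $C_1$ is a large constant.

{\it Step 1: interactions of range $2t$.} Call a model {\it short} if its
couplings are $a_xa_yK^{0,t}_{xy}$ and its fields satisfy $b_x\cdot e\ge H/2$. Let
$F'$ be a monomial of fixed degree. Let $G$ be either a component of
$\langle F';S_y\rangle$, with $y$ at distance $d$ from the support of $F'$, or
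the difference of the expectations of $F'$ in two short models whose parameters
agree within distance $d$ of that support. We claim that
\begin{equation}\label{SHORT}
|G|\le\ell^C\exp(-c\,dH/t).
\end{equation}
Add $\zeta e$ to all the fields, with $\zeta\in[\zeta_0,2\zeta_0]$ and $\zeta_0$ a
large constant. The single-spin conditional laws are proportional to
$e^{B\cdot S}$ with $B\cdot e\ge\zeta_0-C$. Their variances tend to zero as
$\zeta_0\to\infty$, and they bound the Lipschitz constant of the dependence on
$B$ in the Wasserstein distance. So Dobrushin's matrix has range $2t$ and row
sums at most $1/2$, and the comparison theorem \cite{Fol} gives
$|G(\zeta)|\le C2^{-d/(2t)}$. Now \eqref{SHORT} follows from \eqref{GROW} and
\eqref{TWO}, used with $H/2$ and $\zeta_0$ in place of $h$ and $H$.

By \eqref{EXP}, $H\ell/t$ is at least a positive power of $\ell$. We use
\eqref{ROW} for $|x-y|\le\ell$ and \eqref{SHORT} for the other terms, and find
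that in a short model, for large $\ell$,
\begin{equation}\label{WROW}
\sum_y|\langle S_x;S_y\rangle|\,e^{|x-y|/\ell}\le C/H,
\end{equation}
with $C$ independent of $C_1$. Likewise
$\sum_y|\langle F;S_y\rangle|\,e^{|y-x_0|/\ell}\le\ell^C$.

{\it Step 2: an intermediate field.} We add $\zeta e$, with $\zeta\in[H,2H]$, to
the fields of the two given models, and claim that
\begin{equation}\label{MID}
|\langle F\rangle_1-\langle F\rangle_2|\le\epsilon_*:=
\ell^C\big(e^{-cW/\ell}+e^{-ct^{2-s}}\big).
\end{equation}
Let $K'$ be the restriction of $K^{t,\ell}$ to $\Lambda$. For each model let
$\psi:=K'(aS)+\xi'$, where $\xi'$ is an independent Gaussian field with
covariance $K'$ in each component. As in Lemma~\ref{OBS}, given $\psi$ the spins
have couplings $a_xa_yK^{0,t}_{xy}$ and fields $b_x+\zeta e+a_x\psi_x$. The density
of $\psi$ with respect to the law of $\xi'$ is proportional to the corresponding
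partition function. Hence the law of $\psi$ is invariant for the diffusion
$$ d\psi=\big(-\psi+K'\mathsf M(\psi)\big)\,d\tau+\sqrt{2K'}\,dB_\tau,
\qquad\mathsf M_x(\psi):=a_x\langle S_x\rangle_\psi .$$
On the convex set $\mathcal K:=\{\max_x|\psi_x|\le H/2\}$ the conditional model
is short. If $C_1$ is large, then $|K'(aS)|\le H/4$, and so
$\PP(\psi\notin\mathcal K)\le\ell^Ce^{-ct^{2-s}}$.

We run the two diffusions $\psi^1,\psi^2$ in equilibrium, with the same Brownian
motion. Their difference $\Delta$ solves
$\dot\Delta=-\Delta+K'(\mathsf M^1(\psi^1)-\mathsf M^2(\psi^2))$. We use the norm
$\|\Delta\|:=\max_xe^{-|x-x_0|/\ell}|\Delta_x|$, for which $K'$ has operator norm
at most $Ct^{-s}$. By \eqref{WROW}, $\mathsf M^1$ is $(C/H)$-Lipschitz on
$\mathcal K$. On $\mathcal K$ we also have
$\|\mathsf M^1(\psi)-\mathsf M^2(\psi)\|\le\ell^Ce^{-cW/\ell}$: this follows from
\eqref{SHORT} at the sites with $|x-x_0|\le W/2$, and from the weight in the norm
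at the others. Outside $\mathcal K$ we use $|\mathsf M^i_x|\le1$. For $C_1$ large,
Duhamel's formula then gives
$$ \limsup_{\tau\to\infty}\EE\|\Delta_\tau\|
\le\tfrac12\limsup_{\tau\to\infty}\EE\|\Delta_\tau\|+\epsilon_* ,$$
and the left-hand side is finite. Hence it is at most $2\epsilon_*$. Finally,
$\langle F\rangle_1-\langle F\rangle_2=
\EE[\langle F\rangle_{1,\psi^1_\tau}-\langle F\rangle_{2,\psi^2_\tau}]$ for all
$\tau$. When $\psi^1_\tau,\psi^2_\tau\in\mathcal K$, Step~1 bounds the integrand
by $\ell^C(\|\Delta_\tau\|+e^{-cW/\ell})$. This proves \eqref{MID}, up to renaming
the constants.

{\it Step 3: conclusion.} We apply \eqref{GROW} and \eqref{TWO} once more, with
$h=c_0\ell^{-s}$. Since $h/H\ge c\,\ell^{-s(1-\omega)}$, \eqref{MID} gives, at
$\zeta=0$,
$$ |\langle F\rangle_1-\langle F\rangle_2|\le
\ell^C\exp\Big(-c\,\ell^{\min\{\lambda,\,\omega(2-s)\}-s(1-\omega)}\Big).$$
The exponent of $\ell$ in the exponential is positive, by \eqref{EXP}.
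\end{proof}

We now pass from expectations to total variation. We shall repeatedly use the
following consequence of \eqref{NEG1}: if $b\cdot e\ge c_0\ell^{-s}$ in
$Q_{2\ell\log^2\ell}(x)$, then
\begin{equation}\label{SMALL}
\PP\big(\text{$x$ lies in a negative cluster which leaves $Q_{2\ell\log^2\ell}(x)$}\big)
\text{ is negligible.}
\end{equation}

\begin{lemma}\label{TV}
Suppose that two admissible models, with the same $e$, have the same parameters
in $Q_{3w}$, where $w\ge\delta R$. Then the total variation distance between
their marginals on $Q_w$ is negligible.
\end{lemma}

\begin{proof}
It suffices to compare the two laws of the data $\D$ of $X:=\Lambda\cap Q_w$. By
\eqref{SMALL}, we may restrict to $\{\hat X\subset Q_{2w}\}$. There, by
Lemma~\ref{DATA}(iii), the logarithm of the ratio of the two laws is
\begin{equation}\label{RATIO}
\log\frac{Z_1(\D)}{Z_2(\D)}-\log\frac{Z_1}{Z_2}.
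\end{equation}
To pass from $Z_i$ to $Z_i(\D)$, up to a common factor, we set $a_x=0$ on $\hat X$
and replace $b$ by $b'$ outside $\hat X$. This change is the same for $i=1,2$ and
takes place in $Q_{2w+2\ell}$. Interpolating the parameters linearly, we stay
among admissible models. The derivative of $\log(Z_1/Z_2)$ along the
interpolation is a sum of at most $\ell^C$ terms
$\langle F\rangle_1-\langle F\rangle_2$, with coefficients bounded by
$C(1+\max|v_y|)$. Each $F$ is a component of $S_x$, or a product of components of
$S_x$ and $S_y$, with $x\in Q_{2w+2\ell}$ and $|x-y|\le2\ell$.

By Proposition~\ref{LOC} with $W=w/2$, the absolute value of \eqref{RATIO} is at most
$(1+\max|v_y|)\,\epsilon_\ell$, with $\epsilon_\ell$ negligible. By
Lemma~\ref{DATA}(ii), $\max|v_y|\le\epsilon_\ell^{-1/2}$ outside an event of
negligible probability, and the lemma follows.
\end{proof}

Along a circle surrounding a vortex, the direction $e$ must be allowed to turn.
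The next lemma lets us enlarge the region where two models agree by one square
at a time. Let $w':=3\ell\log^2\ell$, and denote by $Y^+$ the set of sites within
$|\cdot|_\infty$-distance $w'$ of $Y$.

\begin{lemma}\label{GLUE}
Let $\delta R\le w\le R$. Consider two models with couplings $K^{0,\ell}$ on a set
$\Lambda\supset Q_{7w}(x_0)$. Suppose that their fields coincide in $Q_{7w}(x_0)$
and satisfy $b_x\cdot e\ge c_0\ell^{-s}$ there. Let $d(Y)$ be the total variation
distance between their marginals on $Y\cap\Lambda$. Then, for every
$Y\subset\Lambda$,
$$ d\big(Y\cup Q_w(x_0)\big)\le d(Y^+)+\text{a negligible quantity}.$$
\end{lemma}

\begin{proof}
Let $\D$ be the data of $X:=Y\cap Q_{6w}$. By \eqref{SMALL} and
Lemma~\ref{DATA}(iii), outside an event of negligible probability $\D$ is
generated from $S|_{Y^+}$, by the same rule in the two models. We can thus couple
the two copies of $(S|_Y,\D)$ so that they differ with probability at most
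$d(Y^+)$ plus a negligible quantity.

Given a common value of $(S|_Y,\D)$, we are left with two models on
$\Lambda\setminus(Y\cup\hat X)$. By Lemma~\ref{DATA}(i), they have the same
parameters in $Q_{5w}$, and their fields satisfy $b\cdot e\ge c_0\ell^{-s}$ there.
In each of them separately, we condition on the data of the set of sites outside
$Q_{5w}$. By \eqref{SMALL}, the sites removed in this way avoid $Q_{4w}$, outside
an event of negligible probability. The resulting models are then admissible
and have the same parameters in $Q_{3w}$. We conclude by Lemma~\ref{TV}.
\end{proof}

\section{From the blow-down limit to the scale $\ell$}\label{S6}

Proposition~\ref{BLOW} only controls averages at scales comparable to $R$. We
now show that, near a point of continuity of the blow-down, the direction of
the averages does not drift between the scales $R$ and $\ell$.

\begin{proposition}\label{DOWN}
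For every sufficiently small $\eta>0$ there are events $E_R$, satisfying
$\mu(E_R)\ge1-\eta$ for all $\mu\in\G$ and large $R$, with the following
property. Let $u\in\M$ be continuous in a neighborhood of a compact set
$\Sigma\subset B_1$. Then there are $\delta>0$ and a neighborhood $\mathcal U$ of
$u$ in $\mathcal X$ such that, for large $R$, on $E_R\cap\{u_{0,R}\in\mathcal U\}$,
$$ |\Psi^\ell(x)-u(p)|\le C\eta\qquad\text{for all $p\in\Sigma$ and $x\in B_{\delta R}(Rp)\cap\Z^2$.}$$
The constant $C$ does not depend on $\eta$, $u$ or $\Sigma$.
\end{proposition}

\begin{proof}
Let $\ell_i:=2^{-i}R$, so that $\ell=\ell_{i_*}$ with $i_*\le C\log\ell$. Let $\e$
be as in \eqref{ORDER}, and let $i_0$ be large, depending on $\eta$. We define
$E_R$ by requiring that the following hold for all $i_0\le i<i_*$ and
$z\in B_{2R}$:
\begin{enumerate}
\item[(a)] \eqref{ORDER} holds for all $t\in[\ell_i/2,\ell_i]$;
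\item[(b)] if $e$ is a unit vector and $\Psi^{\ell_i}\cdot e\ge i^{-2}$ in
$Q_{3R/i^2}(z)$, then $A(z,t)\cdot e\ge-i^{-2}$ for all $t\in[\e\ell_i/2,\ell_i]$.
\end{enumerate}

{\it The probability of $E_R$.} By a union bound, (a) fails with negligible
probability. As for (b), we have $|\nabla A|\le C/t$. So there is a net of at most
$C_\e4^ii^C$ triples $(z,t,e)$, with $z\in\Z^2$, such that the failure of (b) at
the index $i$ implies that, for one of them,
\begin{equation}\label{NET}
\Psi^{\ell_i}\cdot e\ge\tfrac12i^{-2}\ \text{ in }Q_{2w}(z)
\qquad\text{and}\qquad A(z,t)\cdot e\le-\tfrac12i^{-2},
\end{equation}
where $w:=R/i^2$. Let $\phi$ be the observed field at scale $\ell_i$. By
\eqref{NOISE}, outside an event of negligible probability the first condition in
\eqref{NET} implies $\phi\cdot e\ge h:=\kappa_{\ell_i}i^{-2}/4$ in $Q_{2w}(z)$. We
condition on such a $\phi$ in $Q_{4R}$ and use Lemma~\ref{OBS}. Then we apply \eqref{NEG2}
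with $f=g_t(\cdot-z)$, observing that $L\le Ci^2\ell_i$ and
$\|f\|_\infty\le C(\e\ell_i)^{-2}$. It follows that the probability of \eqref{NET} is at most
$C_\e\,i^2\,4^i\exp(-c\,2^i/i^4)$ plus a negligible quantity. Summing over the net
and over $i\ge i_0$, we get $\mu(E_R)\ge1-\eta$ if $i_0$ and then $R$ are large.

{\it The inductive step.} Fix $p\in\Sigma$ and let $e_0:=u(p)/m$. Let
$\Gamma_\theta$ be the cone of vectors which form an angle at most $\theta$ with
$e_0$, and let
$$ D_\theta:=\{v\in\Gamma_\theta\,:\,|v|\le m+\eta,\ v\cdot e_0\ge m-C_2\eta\},$$
with $C_2$ a large constant. This set is convex, and for $\theta\le\eta$ it lies
within $C\eta$ of $u(p)$. We claim that on $E_R$, for $i_0\le i<i_*$,
$\theta\le\eta$ and $\rho\le1/2$,
\begin{equation}\label{STEP}
\begin{split}
&\Psi^{\ell_i}\in D_\theta\ \text{ in }B_{\rho R}(Rp)\\
&\qquad\Longrightarrow\quad
\Psi^{\ell_{i+1}}\in D_{\theta+Ci^{-2}}\ \text{ in }B_{(\rho-7i^{-2})R}(Rp).
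\end{split}
\end{equation}
Let $\theta':=\theta+C'i^{-2}$, with $C'$ large. Every unit vector $e$ in the dual
cone of $\Gamma_{\theta'}$ satisfies $\Psi^{\ell_i}\cdot e\ge i^{-2}$ in
$B_{\rho R}(Rp)$. By (b), therefore,
\begin{equation}\label{CONE}
\operatorname{dist}(A(z,t),\Gamma_{\theta'})\le i^{-2}
\end{equation}
for $z\in B_{(\rho-5i^{-2})R}(Rp)$ and $t\in[\e\ell_i/2,\ell_i]$. In particular
$A\cdot e_0\ge|A|\cos\theta'-2i^{-2}$ at these points.

Now let $z\in B_{(\rho-6i^{-2})R}(Rp)$ and $t\in[\ell_i/2,\ell_i]$. The vector
$A(z,t)$ differs by at most $C\e$ from $\int g_t(z-z')A(z',\e t)\,dz'$. So (a)
gives
$$ A(z,t)\cdot e_0\ge(m-\eta)\cos\theta'-2i^{-2}-C\e\ge m-C_2\eta .$$
Together with \eqref{CONE} and (a), this shows that
$A(z,t)\in D_{\theta+Ci^{-2}}$. By \eqref{PSI}, $\Psi^{\ell_{i+1}}(x)$ is a convex
combination of $\Psi^{\ell_i}(x)$ and of values $A(z,t)$ with
$t\in[\ell_i/2,\ell_i]$ and $|z-x|\le t$. This proves \eqref{STEP}.

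{\it The initial step.} The point $u(p)$ lies in the interior of $D_{\eta/2}$,
with a margin independent of $p$. Choose $\delta<1/4$ so that the oscillation of
$u$ in each ball $B_{3\delta}(p)$, $p\in\Sigma$, is less than half this margin. By
\eqref{PSI}, for fixed $i_1$ and as $R\to\infty$,
$$ \Psi^{\ell_{i_1}}(x)=(k_{i_1}*u_{0,R})(x/R)+o(1)$$
uniformly, where the $k_{i_1}\in L^1(\R^2)$ form an approximate identity as
$i_1\to\infty$. We fix $i_1\ge i_0$ large, and then choose $\mathcal U$ so that
$\Psi^{\ell_{i_1}}\in D_{\eta/2}$ in $B_{2\delta R}(Rp)$ for all $p\in\Sigma$,
whenever $u_{0,R}\in\mathcal U$ and $R$ is large. We may assume that
$\sum_{i\ge i_1}Ci^{-2}\le\eta/2$ and $\sum_{i\ge i_1}7i^{-2}\le\delta$. Iterating
\eqref{STEP} up to $i_*$ completes the proof.
\end{proof}

\section{Comparison with a translate and proof of Theorem~\ref{TI}}\label{S7}

We now have all the ingredients to prove the main result.

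\begin{proof}[Proof of Theorem~\ref{TI}]
Let $\mu\in\G$, and let $\mu'\in\G$ be its translate by a unit vector of the
lattice. Let $\Lambda:=Q_{2R}$, and let $\phi$ denote the restriction to $\Lambda$
of the observed field at scale $\ell$.

First we claim that
\begin{equation}\label{CHEAP}
\begin{gathered}
\text{the total variation distance between the laws of $\phi$}\\
\text{under $\mu$ and under $\mu'$ tends to zero as $R\to\infty$.}
\end{gathered}
\end{equation}
Let $S'$ be the translate of a configuration $S$, with averages $A'$. Then
$|A'(z,t)-A(z,t)|\le C/t$. The fields $\phi$ associated with $S$ and $S'$ are
Gaussian, with the same covariance. They are obtained by integrating the
functions $g_t(x-z)$ against a white noise with drift $A$, respectively $A'$, on
the region $U:=\{t\ge\ell,\ |z|_\infty\le2R+t\}$, equipped with the measure
$\gamma t^{-1-s}dz\,dt$. Hence their relative entropy is at most
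$$ \frac\gamma2\iint_U|A'-A|^2\,\frac{dz\,dt}{t^{1+s}}
\le C\int_\ell^\infty\frac{(R+t)^2}{t^{3+s}}\,dt\le\frac{CR^2}{\ell^{2+s}}
\le C\ell^{2\lambda-s}.$$
This tends to zero by \eqref{EXP}, uniformly in $S$. Pinsker's inequality and
integration in $S$ give \eqref{CHEAP}.

Next, fix a small $\eta>0$, so that the error $C\eta$ in Proposition~\ref{DOWN}
is at most $m/4$. By \eqref{REG}, every $u\in\M$ is continuous near some circle
$\Sigma=\partial B_\rho$ with $\rho\in(1/2,1)$. Finitely many of the corresponding
open neighborhoods $\mathcal U$ cover $\M$. Let $\delta\le1/4$ be at most the
smallest of the associated numbers $\delta$. We say that $\phi$ is {\it good} if,
for one of these finitely many circles and for each of its points $p$, there is
a unit vector $e$ such that
$$ \phi_x\cdot e\ge\tfrac12m\kappa_\ell\qquad\text{for all }x\in B_{\delta R}(Rp)\cap\Z^2.$$
By Propositions~\ref{BLOW} and~\ref{DOWN} and by \eqref{NOISE}, $\phi$ is good
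with $\mu$-probability at least $1-\eta-o(1)$.

Fix a good $\phi$, with circle $\partial B_\rho$. Consider any two models on
$\Lambda$ with couplings $K^{0,\ell}$ whose fields equal $\phi$ in $Q_{3R/2}$. We
claim that
\begin{equation}\label{SCREEN}
d(B_{R/2})\ \text{ is negligible,}
\end{equation}
in the notation of Lemma~\ref{GLUE}. Let $w:=\delta R/20$. Choose sites
$x_1,\dots,x_M$ within distance $1$ of $\partial B_{\rho R}$, with $M\le C/\delta$,
such that the squares $Q_{w/2}(x_j)$ contain all the sites within distance $2\ell$
of this circle. Set $Y_0:=\varnothing$ and $Y_j:=\bigcup_{i\le j}Q_{w-jw'}(x_i)$. We
apply Lemma~\ref{GLUE} at $x_j$, with the direction $e$ provided there by the
definition of good field, and with $Y:=\bigcup_{i<j}Q_{w-jw'}(x_i)$. Since
$Y^+\subset Y_{j-1}$ and $Y_j\subset Y\cup Q_w(x_j)$, we find that
$d(Y_j)\le d(Y_{j-1})$ up to a negligible quantity. Thus $d(Y_M)$ is negligible.
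As $Mw'\le w/2$ for large $R$, the set $Y_M$ contains all the sites within
distance $2\ell$ of $\partial B_{\rho R}$. So the conditional law of the spins in
$B_{\rho R}$ given those in $Y_M$ is the same in the two models. This proves
\eqref{SCREEN}.

By Lemma~\ref{OBS}, the conditional laws of $S|_\Lambda$ given $\phi$, under $\mu$
and under $\mu'$, are mixtures of models of this kind. We couple the two observed
fields by \eqref{CHEAP}, and then the spins by \eqref{SCREEN}. It follows that the
marginals of $\mu$ and $\mu'$ on $B_{R/2}$ are at total variation distance at most
$\eta+o(1)$. Letting $R\to\infty$ and then $\eta\to0$, we conclude that $\mu=\mu'$.
\end{proof}

\section{Pure phases and proof of Theorem~\ref{CLASS}}\label{S8}

It remains to show that an extremal state is determined by its magnetization.

\begin{proof}[Proof of Theorem~\ref{CLASS}]
By Theorem~\ref{TI}, $\G=\Gi$. The extremal Gibbs measures are therefore the
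ergodic elements of $\Gi$. By Lemma~\ref{SAME}, each of them has magnetization
$me$ for some unit vector $e$, and every $e$ occurs, by rotation invariance.

Let $\mu$ be ergodic with $\mu(S_0)=me$, let $F$ be a fixed monomial, and let
$\eta>0$ be small. By the ergodic theorem, $u_{0,R}$ converges in probability to
the constant map $me$, which thus belongs to $\M$. We apply Proposition~\ref{DOWN}
with $\Sigma=\{0\}$, together with \eqref{NOISE}. With probability at least
$1-\eta-o(1)$,
$$ |\phi_x-m\kappa_\ell e|\le C\eta\kappa_\ell\qquad\text{for all }x\in Q_{7w},
\qquad\text{where }w:=\delta R/20 .$$
We condition on such a $\phi$ in $Q_{2R}$, on the spins outside $Q_{2R}$, and then
on the data of $Q_{2R}\setminus Q_{5w}$. By Lemmas~\ref{OBS} and~\ref{DATA} and by
\eqref{SMALL}, outside an event of negligible probability we obtain an admissible
model with $b\cdot e\ge m\kappa_\ell/2$, whose parameters in $Q_{3w}$ are
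$(1,\phi_x)$.

By \eqref{ROW}, replacing these parameters with $(1,m\kappa_\ell e)$ changes
$\langle F\rangle$ by at most $C_F\eta$. After this replacement, by
Proposition~\ref{LOC}, $\langle F\rangle$ is negligibly close to the expectation
$\langle F\rangle_R$ in the model on $Q_{3w}$ with constant parameters
$(1,m\kappa_\ell e)$. Hence
$$ |\mu(F)-\langle F\rangle_R|\le C_F\,\eta+o(1).$$
The number $\langle F\rangle_R$ does not depend on $\mu$. Since $\eta$ is
arbitrary, two ergodic Gibbs measures with magnetization $me$ agree on all
monomials, and so they coincide. We denote this measure by $\mu^e$.

The extremal decomposition now writes every $\mu\in\G$ as $\int\mu^e\,d\rho(e)$.
Finally, if $\mu(S_0)=me_0$ with $|e_0|=1$, then $\int e\,d\rho(e)=e_0$. This forces
$\rho$ to be the Dirac mass at $e_0$, and so $\mu=\mu^{e_0}$.
\end{proof}

\end{document}
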